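\documentclass[a4paper,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{fullpage,booktabs}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}
\theoremstyle{definition}
\newtheorem{definition}{Definition}

\newcommand{\eps}{\varepsilon}
\newcommand{\Ot}{\widetilde O}
\newcommand{\A}{\mathcal A}
\newcommand{\I}{\mathcal I}
\newcommand{\PP}{\mathcal P}
\newcommand{\Z}{\mathbb Z}
\newcommand{\ex}[1]{\langle #1\rangle}

\title{Listing Even Cycles Faster via Uniform Path Systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Fix $k\ge2$. Dahlgaard, Knudsen and St\"ockel [STOC 2017] showed how to find one cycle of length $2k$ in an undirected graph with $m$ edges in $O(m^{2k/(k+1)})$ time. For every $k\ge3$ it has been open whether all $t$ such cycles can be listed in $\Ot(m^{2k/(k+1)}+t)$ time. The best known bound was $\Ot(m^{(2k^2-k+1)/(k^2+1)}+t)$, due to Nakos, Ngo and Panayi [2026].

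We answer the question affirmatively for every $k$. Our algorithm is deterministic and combinatorial, and after $\Ot(m^{2k/(k+1)})$ preprocessing it enumerates the $2k$-cycles with polylogarithmic delay. It also yields the bound $\Ot(n^2+t)$ for graphs with $n$ nodes, previously known only for $4$-cycles and $6$-cycles.

The bound we prove was known to follow from the Unbalanced Supersaturation Conjecture of Jin and Zhou. We show that this conjecture is false. Our algorithm instead grows tables that hold one path per pair of endpoints, and we prove that this process can only get stuck in a graph with many $2k$-cycles.
\end{abstract}

\section{Introduction}
Let $G=(V,E)$ be a simple undirected graph with $n$ nodes and $m$ edges, let $k\ge2$ be a constant, and let $t$ be the number of cycles of length $2k$ in $G$. By a theorem of Bondy and Simonovits~\cite{BS}, $t>0$ as soon as $m$ exceeds $100kn^{1+1/k}$. Yuster and Zwick~\cite{YZ} turned the ideas behind this theorem into an $O(n^2)$ algorithm for finding a $2k$-cycle. Dahlgaard, Knudsen and St\"ockel~\cite{DKS} then obtained the bound $O(m^{2k/(k+1)})$, which is better at all densities below the threshold.

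We consider the problem of reporting \emph{all} $2k$-cycles. Unless detection is improved as well, the best one can hope for is $\Ot(m^{2k/(k+1)}+t)$ time. This was achieved for $k=2$ by Jin and Xu~\cite{JX} and by Abboud, Khoury, Leibowitz and Safier~\cite{AKLS}, and it is posed as an open problem for larger $k$ in~\cite{VW,NNP}. The method of Alon, Yuster and Zwick~\cite{AYZ97} gives $\Ot(m^{2-1/k}+t)$. Vassilevska Williams and Westover~\cite{VW} lowered the exponent to $8/5$ for $k=3$, and Nakos, Ngo and Panayi~\cite{NNP} lowered it to $(2k^2-k+1)/(k^2+1)$ in general. We close the remaining gap.

\begin{theorem}\label{thm:main}
For every fixed $k\ge2$ there is a deterministic algorithm that, after $\Ot(m^{2k/(k+1)})$ preprocessing time, outputs every $2k$-cycle of $G$ exactly once with delay $\Ot(1)$. In particular, all $2k$-cycles can be listed in time $\Ot(m^{2k/(k+1)}+t)$.
\end{theorem}

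Here $\Ot$ hides a factor $(\log m)^{O(1)}$ whose exponent depends on $k$. If only one cycle is wanted, the algorithm of~\cite{DKS} remains faster by this factor. Table~\ref{tab} compares the exponents.

\begin{table}[ht]
\centering
\begin{tabular}{lcccc}
\toprule
 & $C_6$ & $C_8$ & $C_{10}$ & $C_{2k}$\\
\midrule
Listing~\cite{AYZ97} & $5/3$ & $7/4$ & $9/5$ & $2-1/k$\\
Listing~\cite{VW,NNP} & $8/5$ & $29/17$ & $23/13$ & $2-(k+1)/(k^2+1)$\\
Listing, Theorem~\ref{thm:main} & $3/2$ & $8/5$ & $5/3$ & $2-2/(k+1)$\\
\midrule
Finding one cycle~\cite{DKS} & $3/2$ & $8/5$ & $5/3$ & $2-2/(k+1)$\\
\bottomrule
\end{tabular}
\caption{The exponent of $m$ in the running time.}\label{tab}
\end{table}

\subsection{Hardness of listing cycles}
Lower bounds for detection carry over to listing. The exponent in Theorem~\ref{thm:main} is therefore optimal among combinatorial algorithms for $k=3$ under the combinatorial Boolean matrix multiplication conjecture~\cite{DKS}, and for all odd $k$ under the combinatorial clique hypothesis~\cite{LV}. For any $k$, a smaller exponent would give a truly subquadratic detection algorithm in terms of $n$~\cite{DKS}, contrary to a conjecture of Yuster and Zwick~\cite{YZ}.

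\subsection{Other results}
Jin, Vassilevska Williams and Zhou~\cite{JVZ} list $6$-cycles in $\Ot(n^2+t)$ time. They ask whether this extends to longer even cycles, and whether polylogarithmic delay is possible. Both questions have a positive answer.

\begin{corollary}\label{cor:dense}
Theorem~\ref{thm:main} also holds with $n^2$ in place of $m^{2k/(k+1)}$.
\end{corollary}

The algorithms of~\cite{VW,NNP} rest on weak forms of the \emph{Unbalanced Supersaturation Conjecture} of Jin and Zhou~\cite[Conjecture~25]{VW}. It asserts that a bipartite graph with sides $A,B$ and $m\ge100k\,(|A|+|B|+(|A||B|)^{(k+1)/2k})$ edges has $\Omega(m^{2k}/(|A||B|)^k)$ cycles of length $2k$. The full conjecture would imply the listing bound of Theorem~\ref{thm:main}. However, it fails for $k=3$, whatever constant replaces $100k$.

\begin{proposition}\label{prop:false}
For every fixed integer $r\ge3$ there are bipartite graphs with sides $A,B$ and $|B|\to\infty$ that satisfy
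\[
m\ge\frac r3\left(|A|+|B|+(|A||B|)^{2/3}\right)\qquad\text{and}\qquad\frac{m^6}{(|A||B|)^3}\ge|B|^3,
\]
but have at most $|B|^{2+o(1)}$ cycles of length $6$.
\end{proposition}

\subsection{Uniform path systems}\label{sec:systems}
We write $x_I$ for the restriction of a tuple $x$ to a set $I$ of positions, and $\pi_I(R)=\{x_I:x\in R\}$.

\begin{definition}
A \emph{system} on a finite set $X$ of positions consists of a family $\I$ of nonempty subsets of $X$ and a \emph{table} $R_I\subseteq V^I$ for each $I\in\I$. It \emph{covers} $x\in V^X$ if $x_I\in R_I$ for all $I\in\I$. A \emph{subsystem} is obtained by deleting tuples from the tables. For $J\subseteq X$ the \emph{join} on $J$ is
\[
W_J=\{x\in V^J: x_I\in R_I\text{ for all }I\in\I\text{ with }I\subseteq J\}.
\]
The system is \emph{$K$-uniform} if its tables are nonempty and, for all $I\subsetneq J$ in $\I$, we have $R_I=\pi_I(R_J)$ and the numbers of extensions in $R_J$ of any two members of $R_I$ differ by a factor of at most $K$. \emph{Uniform} means $O(1)$-uniform.
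\end{definition}

Suppose that $V$ is partitioned into color classes $V_j$, $j\in\Z_{2k}$. For integers $i\le j<i+2k$, the \emph{arc} $[i,j]$ consists of the positions $i,i+1,\dots,j$ modulo $2k$ and has length $j-i$. A path \emph{along} this arc is a path $(x_i,\dots,x_j)$ with $x_l\in V_l$ for all $l$. A \emph{colorful cycle} is a cycle $(x_0,\dots,x_{2k-1})$ with $x_l\in V_l$ for all $l$.

\begin{definition}
A \emph{path system with budget $T$} is a system on $\Z_{2k}$ of the following form. Its index family $\A$ consists of arcs of length at most $k$, contains all arcs of length at most $1$, and is closed under taking subarcs. Each table $R_I$ consists of at most $T$ paths along $I$, no two with the same pair of ends.

A \emph{minimal missing arc} is an arc of length at most $k$ that is not in $\A$, although all its proper subarcs are. A uniform path system is \emph{stuck} if
\begin{enumerate}
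\item[(S1)] $|R_{[j,j]}|>T/m$ for every $j$;
\item[(S2)] there is no $j$ such that both $[j,j+k]$ and $[j-k,j]$ belong to $\A$; and
\item[(S3)] $|W_J|>T$ for every minimal missing arc $J$.
\end{enumerate}
\end{definition}

If one of these conditions fails, our algorithm makes progress in $\Ot(T)$ time. The main lemma says that this always happens when the budget is large enough.

\begin{lemma}\label{lem:main}
For all $k\ge2$ and $K\ge1$ there is a constant $c$ with the following property. If $T\ge\max\{4,t\}$ and $T\ge m^{2k/(k+1)}(\log T)^c$, then no $K$-uniform path system with budget $T$ is stuck.
\end{lemma}

Uniformity can be arranged at a polylogarithmic cost.

\begin{lemma}\label{lem:cover}
Consider a system on $O(1)$ positions whose tables have size at most $N$, where $N\ge4$. In time $N(\log N)^{O(1)}$ one can compute $(\log N)^{O(1)}$ uniform subsystems such that every tuple covered by the system is covered by at least one of them. All constants depend only on the number of positions.
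\end{lemma}

\subsection{Techniques and overview}
The algorithm repeatedly makes its tables uniform and joins two of them into a table of longer paths. It keeps one path for each pair of ends and remembers which path replaced each discarded one. The cycles through discarded paths are recovered at the end by undoing the replacements.

To prove Lemma~\ref{lem:main}, we take a stuck system and construct more than $T$ cycles. These need not be colorful: since $G$ is undirected, they may run back and forth through the color classes. The basic tool (Lemma~\ref{lem:collision}) turns many paths with common ends into many $2k$-cycles, and we use it three times. First we show that arcs of length at most $k-3$ have small joins. From this we deduce that a typical path in any join is essentially determined by its ends, so that $|R_{[j,j]}|\cdot|R_{[j+k,j+k]}|$ is at least about $T$ for every $j$. Finally, we choose a pair of adjacent positions that is densest in a suitable sense, and find a denser one.

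\subsection{Related work}
\paragraph{Listing algorithms.}
The algorithms of~\cite{VW,NNP} are analyzed by counting the capped $k$-walks introduced in~\cite{DKS}. We do not use such a count. Our reduction from listing a prescribed number of cycles to listing all of them is taken from~\cite{JVZ}, which also stores $3$-paths according to whether their subpaths have replacements. Building paths from canonical subpaths resembles the locally shortest paths of Demetrescu and Italiano~\cite{DI}, and undoing replacements is in the spirit of reverse search~\cite{AF}.

\paragraph{Uniform decompositions.}
Alon et al.~\cite{ANSTV} partition an explicitly given set of tuples into polylogarithmically many uniform parts. The strategy of computing all small joins and splitting into uniform instances is due to Marx~\cite{Marx}. Abo Khamis and Chen~\cite{AC} recently gave an algorithm of this kind that loses only an arbitrarily small constant in the exponent. Our search procedure follows the same strategy. In Lemma~\ref{lem:cover} we keep the loss polylogarithmic by merging branches of the recursion.

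\paragraph{Extremal arguments.}
Lengthening a cycle by zigzagging between the levels of a search tree goes back to~\cite{BS,FS}, and is used for counting in~\cite{JY}. Passing to a shortest subpath whose ends are joined in many ways is the idea behind the admissible paths of Conlon, Janzer and Lee~\cite{CJL}. Lemma~\ref{lem:collision} and its applications combine these two ideas.

\subsection{Notation}
Paths and cycles have distinct nodes, while walks may repeat nodes. We assume that $m\ge2$ and that $G$ has no isolated nodes, so $n\le2m$. Logarithms are in base $2$, and implicit constants may depend on $k$. All sets are stored in balanced search trees.

\section{Listing even cycles}\label{sec:alg}
Here we derive Theorem~\ref{thm:main} from Lemmas~\ref{lem:main} and~\ref{lem:cover}, which are proved in Sections~\ref{sec:stuck} and~\ref{sec:omitted}. Fix a coloring and a budget $T\ge2m$.

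Order the colorful cycles lexicographically. Order the paths along each arc lexicographically too, reading their positions in the order inherited from $0,1,\dots,2k-1$. If a segment of a colorful cycle is replaced by another path along the same arc with the same ends, the result is again a colorful cycle, because the color classes are disjoint. If the new segment is smaller, so is the new cycle.

To \emph{prune} a set of paths along an arc, we keep only the smallest path $Q$ for each pair of ends. For every other path $P$ with these ends we record the \emph{rule} $P\to Q$, unless $P$ already has a rule.

The procedure $\textsc{Search}(S)$ takes a path system $S$, records rules, and reports some colorful cycles, which we call \emph{seeds}. It applies Lemma~\ref{lem:cover} to $S$ and treats each resulting uniform path system by the first case that applies.
\begin{enumerate}
\item \emph{Some $j$ has $|R_{[j,j]}|\le T/m$.} Start with the one-node paths in $R_{[j,j]}$. For $l=1,\dots,2k-1$, extend the current paths by all edges into $V_{j+l}$, and prune. Finally, report the paths whose ends are adjacent as seeds.
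\item \emph{Some $j$ has $[j,j+k],[j-k,j]\in\A$.} Whenever a path from each of these two tables have the same ends, report their union as a seed.
\item \emph{Some minimal missing arc $J$ has $|W_J|\le T$.} Compute and prune $W_J$, add it as the table of $J$, and call \textsc{Search} on the resulting path system.
\item Otherwise the system is stuck, and the entire search \emph{fails}.
\end{enumerate}
The initial system has only the arcs of length $0$ and $1$, with all paths along them.

\begin{lemma}\label{lem:search}
The search takes $T(\log T)^{O(1)}$ time. If it does not fail, then all colorful cycles can be listed in $O((t+1)\log T)$ additional time.
\end{lemma}
\begin{proof}
Each recursive call adds an arc, so the depth is $O(k^2)$ and only $(\log T)^{O(1)}$ uniform systems are treated. In case~1, an extended path is determined by its first node and its last edge, so each round creates at most $T$ paths. In case~2 there is at most one seed for each path in $R_{[j,j+k]}$. For a minimal missing arc $J=[i,j]$, the set $W_J$ consists of the pairs from $R_{[i,j-1]}$ and $R_{[i+1,j]}$ that agree on $[i+1,j-1]$. By sorting, we can compute its size, and the set itself if the size is at most $T$. Thus each uniform system costs $O(T\log T)$ time, apart from the recursive call.

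Suppose that the search does not fail. We claim that every colorful cycle covered by the argument of a call is a seed or has a segment with a rule. Indeed, such a cycle is covered by one of the uniform subsystems. In cases~1 and~2 it is reported unless one of its segments is discarded. In case~3, either its segment along $J$ is discarded or it is covered by the argument of the recursive call. The claim follows by induction. The initial system covers all colorful cycles.

Now start with the seeds, and process each newly found cycle $C$ as follows. For every segment $Q$ of $C$ and every rule $P\to Q$, produce the cycle obtained by replacing $Q$ with $P$. A colorful cycle that is not a seed is produced in this way from a smaller colorful cycle, so by induction all of them are found. Each path has at most one rule, so each cycle is produced at most once per arc. If the rules are indexed by their right-hand sides, this takes $O((t+1)\log T)$ time.
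\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
\emph{Listing all cycles.} By derandomized color-coding~\cite{AYZ95}, we can compute $O(\log n)$ colorings in $\Ot(n)$ time such that every sequence of $2k$ distinct nodes receives the colors $0,\dots,2k-1$, in this order, in at least one of them. For each coloring, run the search with $T=2m,4m,8m,\dots$ until it succeeds, and list the colorful cycles. Discard duplicates. Since $t\le m^{O(1)}$, Lemma~\ref{lem:main} guarantees success for some $T=O(m^{2k/(k+1)}\log^cm+t)$. The total time is $\Ot(M+t)$, where $M=\lceil m^{2k/(k+1)}\rceil$.

\emph{Listing $\min\{s,t\}$ cycles in $\Ot(M+s)$ time.} We follow~\cite{JVZ}. Let $G_i$ be the graph induced by the first $i$ nodes $v_1,\dots,v_i$. Running the above algorithm with a time limit of $\Ot(M+s)$, we can decide whether $G_i$ has fewer than $s$ cycles of length $2k$, and list them if so. Find the largest such $i$ by binary search. If $i=n$ we are done. Otherwise $G_{i+1}$ has at least $s$ cycles. For each coloring with $v_{i+1}\in V_0$, the colorful cycles of $G_{i+1}$ through $v_{i+1}$ are the source--sink paths of a layered acyclic graph of size $O(m)$. Delete the nodes that cannot reach the sink, and generate up to $s$ of these paths by backtracking, in $O(m+s)$ time. Either some coloring yields $s$ cycles, or we obtain all cycles of $G_{i+1}$ that are not in $G_i$. In both cases we now have at least $s$ cycles.

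\emph{Bounding the delay.} Call the last procedure with $s=2^iM$ for $i=0,1,\dots$, until a call returns fewer cycles than requested. Call $0$ is the preprocessing. During call $i+1$, output known cycles that have not yet been output, at an even pace, until $2^iM$ have been output in total. This spreads at least $2^{i-1}M$ outputs over $\Ot(2^iM)$ time. After the last call all cycles are known, and we output the remaining ones.
\end{proof}

\section{Ruling out stuck systems}\label{sec:stuck}
This section proves Lemma~\ref{lem:main}. Suppose that it fails for some $k$ and $K$. Then for each $c=1,2,\dots$ there is a colored graph with a stuck $K$-uniform path system whose budget satisfies $T\ge\max\{4,t\}$ and $T\ge m^{2k/(k+1)}(\log T)^c$. In particular $T\to\infty$. We derive a contradiction from this sequence.

\paragraph{Exponents.}
The following convention lets us ignore polylogarithmic factors. Every object is now a sequence indexed by $c$, and implicit constants do not depend on $c$. Fix a non-principal ultrafilter on the indices, and read each statement as holding for almost all $c$. A choice among boundedly many alternatives, such as the family $\A$, can then be regarded as constant.

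Put $\lambda=T^{1/(2k)}$. The \emph{exponent} $\ex a$ of a positive quantity $a$ is $\log a/\log\lambda$, taken modulo sequences that are $O(\log\log T/\log T)$. Real sequences modulo these form a totally ordered real vector space containing $\mathbb R$, so linear inequalities between exponents obey the usual rules. Concretely, $\ex a\le\ex b$ means that $a\le b(\log T)^{O(1)}$, and $\ex a<\ex b$ means that $b/a$ exceeds every fixed power of $\log T$. The exponent of a set is that of its size. Our assumptions give
\[
\ex T=2k\qquad\text{and}\qquad\ex m<k+1.
\]

\paragraph{Interval systems.}
An \emph{interval system} is a uniform system on $\{0,\dots,p\}$, where $p\le k$, whose tables consist of walks in $G$, and whose index family consists of intervals, contains all intervals of length at most $1$, and is closed under subintervals. The restriction of the stuck system to an arc of length at most $k$ is an example. For an interval $J=[i,j]$ we write
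\[
h(J)=h[i,j]=\ex{W_J},\qquad \nu_j=h[j,j].
\]
The next two lemmas are proved in Section~\ref{sec:omitted}.

\begin{lemma}\label{lem:glue}
In an interval system, the joins $W_J$ over all intervals $J$ form a uniform system, and $W_J=R_J$ if $J$ has a table. If $i<j$ and $[i',j]$ is the longest subinterval of $[i,j]$ that ends at $j$ and has a table, then
\begin{equation}\label{eq:step}
h[i,j]-h[i,j-1]=h[i',j]-h[i',j-1].
\end{equation}
The mirror image of this identity also holds. Moreover, $h$ is monotone under inclusion, and for $i\le j\le l$,
\begin{equation}\label{eq:sub}
h[i,l]\le h[i,j]+h[j,l]-\nu_j.
\end{equation}
\end{lemma}

A \emph{regular part} of $W_J$ is a set $\PP\subseteq W_J$ of paths such that $\ex\PP=h(J)$ and the projections of $\PP$ to all nonempty subsets of $J$ form a uniform system.

\begin{lemma}\label{lem:part}
Suppose that for each $j=1,\dots,p$, either $h[0,j]>h[0,j-1]$ or no walk in $W_{[0,p]}$ has $x_j\in\{x_0,\dots,x_{j-1}\}$. Then $W_{[0,p]}$ has a regular part. The projection of any regular part to a subinterval $J$ is a regular part of $W_J$.
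\end{lemma}

Given a regular part $\PP$, the \emph{multiplicity} of an interval $[i,j]$ is
\[
\sigma[i,j]=\ex{\pi_{[i,j]}(\PP)}-\ex{\pi_{\{i,j\}}(\PP)}\ge0.
\]
By uniformity, it is the exponent of the number of members of $\pi_{[i,j]}(\PP)$ with a given pair of ends, for any pair that occurs. Intervals of length at most $1$ have multiplicity $0$, and
\begin{equation}\label{eq:pigeon}
\sigma[i,j]\ge h[i,j]-\nu_i-\nu_j.
\end{equation}

The following lemma is the only place where we use that $t\le T$.

\begin{lemma}\label{lem:collision}
Let $\PP$ be a regular part of $W_{[0,p]}$ in an interval system, where $2\le p\le k$, and let $\sigma=\sigma[0,p]$. Suppose that $\sigma[0,j]=0$ and $\sigma[j,p]<\sigma$ for all $0<j<p$. Let $q_1,\dots,q_r\in\{1,\dots,p-1\}$ have sum $k-p$, where $r=0$ if $p=k$. Suppose that $h[0,j]>h[0,j-1]$ whenever $p-q_i<j\le p$ for some $i$. Then
\begin{equation}\label{eq:collision}
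h[0,p]+(r+1)\sigma+\sum_{i=1}^r\bigl(h[0,p]-h[0,p-q_i]\bigr)\le2k.
\end{equation}
\end{lemma}
\begin{proof}
We choose paths $P_0,Q_0,P_1,Q_1,\dots,P_r,Q_r\in\PP$ in this order.
\begin{itemize}
\item $P_0$ is arbitrary.
\item $Q_i$ has the same ends as $P_i$, and its interior avoids all earlier paths.
\item For $i\ge1$, $P_i$ agrees with $Q_{i-1}$ in positions $0,\dots,p-q_i$, and its other nodes avoid all earlier paths.
\end{itemize}
The number of members of $\PP$ with the same ends as $P_i$ has exponent $\sigma$. The number of those having a prescribed node in an interior position $j$ has exponent at most $\sigma[0,j]+\sigma[j,p]<\sigma$. Only $O(1)$ nodes must be avoided, so the number of choices for $Q_i$ has exponent $\sigma$. We choose $P_i$ one node at a time. In position $j$ the number of continuations has exponent $h[0,j]-h[0,j-1]>0$, and only $O(1)$ of them are forbidden. Hence the exponent of the number of sequences is at least the left side of~\eqref{eq:collision}.

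Each sequence gives a cycle. Follow $P_0$ to its end. For $i=1,\dots,r$, go back $q_i$ steps along $Q_{i-1}$ and then forward $q_i$ steps along $P_i$. Finally, go back along all of $Q_r$ to the first node, which is common to all the paths. This closed walk has length $2p+2\sum_iq_i=2k$. Since $q_i\le p-1$, it turns at an interior node of $Q_{i-1}$, so the avoidance conditions ensure that its nodes are distinct.

The cycle, together with its starting node and direction, determines $P_0$, $Q_r$, and the last $q_i$ steps of $Q_{i-1}$ and $P_i$ for each $i\ge1$. It also determines both ends of the common prefix of $Q_{i-1}$ and $P_i$. As $\sigma[0,p-q_i]=0$, there are only $(\log T)^{O(1)}$ possibilities for this prefix. So each cycle arises from $(\log T)^{O(1)}$ sequences, and~\eqref{eq:collision} follows from $t\le T$.
\end{proof}

From now on, $h$ and $\nu$ refer to the stuck system, and all arcs have length at most $k$. We use $\tilde h$ for auxiliary interval systems. By (S1) and $\ex m<k+1$,
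\begin{equation}\label{eq:range}
k-1<\nu_j\le h[j,j+1]<k+1\qquad\text{for all }j.
\end{equation}
Call an arc $J$ \emph{heavy} if $h(J)\ge2k$. An arc outside $\A$ contains a minimal missing arc, so it is heavy by (S3) and monotonicity. Thus (S2) gives
\begin{equation}\label{eq:half}
\text{for every $j$, at least one of $[j,j+k]$ and $[j-k,j]$ is heavy.}
\end{equation}

We first show that heavy arcs are long. A short heavy arc would contain a stretch on which the number of paths grows quickly, and walking back and forth on this stretch would give too many cycles.

\begin{lemma}\label{lem:short}
No arc of length at most $k-3$ is heavy.
\end{lemma}
\begin{proof}
Suppose otherwise, so that $k\ge3$, and take a shortest heavy arc. By~\eqref{eq:sub} and~\eqref{eq:range}, arcs of length at most $2$ have $h<k+3\le2k$. We can therefore write our arc as $[i-1,j+1]$ with $1\le j-i\le k-5$. The subarcs of $[i,j]$ are not heavy, so they belong to $\A$.

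\emph{A stretch of fastest growth.} Call a subarc $[u,v]$ of $[i,j]$ with $u<v$ an \emph{excursion} if $\nu_x\ge\max\{\nu_u,\nu_v\}$ for all $u<x<v$. Every subarc of length $1$ is an excursion. Let $\gamma$ be the maximum over all excursions of
\[
\frac{h[u,v]-\max\{\nu_u,\nu_v\}}{v-u}.
\]
For $x,w\in[i,j]$, in either order, write $h(x,w)$ for the value of $h$ on the subarc between them. We claim that
\begin{equation}\label{eq:descend}
h(x,w)\le\nu_x+\gamma|x-w|\qquad\text{if $w$ minimizes $\nu$ on this subarc.}
\end{equation}
This is clear if $x=w$. Otherwise let $y$ be the first position after $x$, going towards $w$, with $\nu_y\le\nu_x$. The subarc between $x$ and $y$ is an excursion, so $h(x,y)\le\nu_x+\gamma|x-y|$. By induction $h(y,w)\le\nu_y+\gamma|y-w|$, and~\eqref{eq:sub} gives the claim.

Let $w$ minimize $\nu$ on $[i,j]$. Applying~\eqref{eq:descend} on both sides of $w$ gives $h[i,j]\le\nu_i+\nu_j-\nu_w+\gamma(j-i)$. Hence
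\[
2k\le h[i-1,j+1]\le h[i-1,i]+h[j,j+1]-\nu_w+\gamma(j-i)<k+3+\gamma(j-i).
\]
It follows that $\gamma>(k-3)/(k-5)$, and in particular
\begin{equation}\label{eq:gamma}
\gamma k>k+2.
\end{equation}

Fix an excursion $[u,v]$ attaining $\gamma$, and let $\ell=v-u$. For $w\in\{u,v\}$ and $0\le d\le\ell$, put $F_w(d)=h(w,x)-\nu_w$, where $x\in[u,v]$ is at distance $d$ from $w$. Then $F_w(0)=0$, and we claim that
\begin{equation}\label{eq:band}
\gamma d\le F_w(d)\le\gamma d+1.
\end{equation}
By symmetry let $w=u$ and $x=u+d$, with $d\ge1$. The position $v$ minimizes $\nu$ on $[x,v]$. So~\eqref{eq:sub} and~\eqref{eq:descend} give
\[
\nu_u+\gamma\ell\le h[u,v]\le h[u,x]+\gamma(\ell-d),
\]
which is the lower bound. The position $u$ minimizes $\nu$ on $[u,x-1]$, so
\[
h[u,x]\le h[x-1,x]+\gamma(d-1)<k+1+\gamma(d-1).
\]
Since $\nu_u>k-1$ and $\gamma>1$, the upper bound follows.

\emph{Walking back and forth.} Let $\phi(0),\dots,\phi(k)$ be the first $k+1$ terms of the periodic sequence $u,u+1,\dots,v,v-1,\dots,u,u+1,\dots$. Call the multiples of $\ell$ \emph{turning points}. Give each interval $I\subseteq[0,k]$ with no turning point in its interior the table $R_{\phi(I)}$, reindexed by $\phi$. This is an interval system.

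If $\tau$ is the last turning point strictly before $z$, and $y\le\tau$, then~\eqref{eq:step} and~\eqref{eq:band} give
\begin{equation}\label{eq:branch}
\tilde h[y,z]-\tilde h[y,z-1]=F_{\phi(\tau)}(z-\tau)-F_{\phi(\tau)}(z-\tau-1)\ge\gamma-1>0.
\end{equation}
Now let $[y,z]$ be any interval containing a turning point. Grow it outwards from that point, using~\eqref{eq:step} and its mirror image. Each piece of length $d$ that runs from a turning point to the next one, or to an end of the interval, contributes $F_u(d)$ or $F_v(d)$, and hence at least $\gamma d$. Therefore, for every turning point $\tau\in[y,z]$,
\begin{equation}\label{eq:grow}
\tilde h[y,z]\ge\nu_{\phi(\tau)}+\gamma(z-y).
\end{equation}

By~\eqref{eq:branch} and Lemma~\ref{lem:part}, the join on $[0,k]$ has a regular part $\PP$. By~\eqref{eq:pigeon}, \eqref{eq:range}, \eqref{eq:gamma} and~\eqref{eq:grow}, we have $\sigma[0,k]>\gamma k-(k+1)>0$. Let $[y,z]$ be a shortest interval of positive multiplicity, and put $p=z-y$. Paths in a table are determined by their ends, so $[y,z]$ has a turning point in its interior. Let $\tau$ be the last one, and put $q=z-\tau$. Then $1\le q\le p-1$.

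Write $k-p=q_1+\dots+q_r$, where all terms equal $q$, except for at most one smaller positive term. By~\eqref{eq:branch} and the choice of $[y,z]$, Lemma~\ref{lem:collision} applies to $\pi_{[y,z]}(\PP)$. The $i$th term of the sum in~\eqref{eq:collision} is $F_{\phi(\tau)}(q)-F_{\phi(\tau)}(q-q_i)$. This is at least $\gamma q_i$ if $q_i=q$, and at least $\gamma q_i-1$ otherwise. Using~\eqref{eq:grow} and~\eqref{eq:range}, we get
\[
2k\ge(k-1)+\gamma p+\gamma(k-p)-1=k-2+\gamma k,
\]
which contradicts~\eqref{eq:gamma}.
\end{proof}

Pruning ensures that paths in the tables are determined by their ends. The next lemma extends this to the joins that were too large to compute.

\begin{lemma}\label{lem:unique}
For every arc $J$, all multiplicities in a regular part of $W_J$ are zero. Consequently, $\nu_j+\nu_{j+k}\ge2k$ for every $j$.
\end{lemma}
\begin{proof}
Suppose that $[u,v]$ is a shortest subarc of positive multiplicity. Then $[u,v]\notin\A$, so it is heavy and has length at least $2$. If $v-u=k$ or $h[u,v]>h[u,v-1]$, then Lemma~\ref{lem:collision}, with all $q_i=1$, gives $h[u,v]+\sigma[u,v]\le2k$, which is impossible. The same argument applies to the reversed paths. Hence $v-u\le k-1$ and
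\[
h[u,v-1]=h[u,v]=h[u+1,v].
\]
Since $[u,v]\notin\A$, the right side of~\eqref{eq:step} is the same for $[u,v]$ and for $[u+1,v]$. Thus $h[u+1,v-1]=h[u+1,v]\ge2k$. But $[u+1,v-1]$ has length at most $k-3$, contradicting Lemma~\ref{lem:short}.

For the second statement, take a heavy arc with ends $j$ and $j+k$, which exists by~\eqref{eq:half}. Its join consists of paths, so it has a regular part. Now apply~\eqref{eq:pigeon}.
\end{proof}

It is convenient to change variables. Call an arc $e=\{a,b\}$ of length $1$ a \emph{link}, and put
\[
\alpha_j=k-\nu_j,\qquad\eps_e=k+1-h(e),\qquad\rho_e=\alpha_a+\alpha_b-\eps_e,\qquad g_e=\rho_e-\eps_e.
\]
By~\eqref{eq:range} and Lemma~\ref{lem:unique},
\begin{equation}\label{eq:signs}
\alpha_j<1,\qquad\eps_e>0,\qquad\alpha_j+\alpha_{j+k}\le0.
\end{equation}
By~\eqref{eq:sub}, extending an arc from its end $a$ across a link $e$ increases $h$ by at most
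\begin{equation}\label{eq:degree}
h(e)-\nu_a=1+\alpha_a-\eps_e.
\end{equation}
The condition $g_e\ge0$ says that the degrees on the two sides of the bipartite graph $R_e$ have product at least about $\lambda^2$. Such a link restricts the heavy arcs that start next to it.

\begin{lemma}\label{lem:fold}
Let $e=\{0,b\}$, where $b\in\{1,-1\}$, be a link with $g_e\ge0$, and let $\zeta=\alpha_0+g_e$. If $[0,k]$ is heavy, then for some $L\in\{1,\dots,k-1\}$,
\begin{equation}\label{eq:fold}
h[0,k-L]+L(1+\zeta)<2k.
\end{equation}
\end{lemma}
\begin{proof}
Put $\delta=h(e)-\nu_0=1+\alpha_0-\eps_e$. Then
\[
\rho_e=g_e+\eps_e>0,\qquad\delta=\rho_e+1-\alpha_b>0,\qquad\delta+\rho_e=1+\zeta.
\]
Form an interval system whose positions $0,1,\dots,k-1,k$ stand for the positions $k-1,k-2,\dots,0,b$ of the stuck system. The intervals with tables are the subintervals of $[0,k-1]$ and of $[k-1,k]$, and their tables are the corresponding joins of the stuck system. This system is uniform by Lemma~\ref{lem:glue}. By~\eqref{eq:step}, for $y\le k-1$,
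\[
\tilde h[y,k]=\tilde h[y,k-1]+\delta=h[0,k-1-y]+\delta.
\]
The first $k$ nodes of each walk have distinct colors, and $\delta>0$. So Lemma~\ref{lem:part} gives a regular part $\PP$ of the full join. By Lemma~\ref{lem:unique}, all subintervals of $[0,k-1]$ have multiplicity zero in $\PP$.

Since the arc $[0,k]$ is heavy, \eqref{eq:sub} gives $h[0,k-1]-\nu_{k-1}\ge2k-h[k-1,k]>k-1$. So by~\eqref{eq:pigeon},
\[
\sigma[0,k]\ge h[0,k-1]+\delta-\nu_{k-1}-\nu_b>k-1+\delta-\nu_b=\rho_e.
\]
Let $y$ be the largest index with $\sigma[y,k]>\rho_e$. Then $y\le k-2$, because $\rho_e>0$. Lemma~\ref{lem:collision} applies to $\pi_{[y,k]}(\PP)$ with $r=y$ and all $q_i=1$, and gives
\[
h[0,k-1-y]+(y+1)\bigl(\delta+\sigma[y,k]\bigr)\le2k.
\]
As $\delta+\sigma[y,k]>1+\zeta$, we may take $L=y+1$.
\end{proof}

We can now finish the argument. Everything in this section is invariant under rotations and reflections of $\Z_{2k}$.

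\begin{proof}[Proof of Lemma~\ref{lem:main}]
Call a link $\{j,j+1\}$ a \emph{pivot} if both $[j,j+k]$ and $[j+1-k,j+1]$ are heavy. A pivot exists. This is clear if all arcs of length $k$ are heavy. Otherwise, since some of them are heavy, there is a $j$ such that $[j,j+k]$ is heavy and $[j+1,j+1+k]$ is not. Then $[j+1-k,j+1]$ is heavy by~\eqref{eq:half}.

\emph{Every pivot $f$ has $g_f>0$.} Rotate so that $f=\{0,1\}$, and let $f'=\{k,k+1\}$. By~\eqref{eq:degree}, every arc $J$ of length $k$ satisfies
\[
h(J)\le2k+\sum_{j\text{ interior to }J}\alpha_j-\sum_{e\subseteq J}\eps_e.
\]
Add these inequalities for the heavy arcs $[0,k]$ and $[1-k,1]$. Their interior positions are $0$, $1$, and the pairs $j,j+k$ for $2\le j\le k-1$. They contain $f$ twice, omit $f'$, and contain every other link once. Using~\eqref{eq:signs}, we obtain
\begin{equation}\label{eq:pivot}
g_f=\alpha_0+\alpha_1-2\eps_f\ge\sum_{e\ne f,f'}\eps_e>0.
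\end{equation}

\emph{An extremal choice.} Let $e^*$ be a link maximizing $\rho_e$, and put $\mu=\rho_{e^*}$. With $f$ as above, $\mu\ge\rho_f>g_f>0$. On the other hand,
\[
\rho_{f'}<\alpha_k+\alpha_{k+1}\le-(\alpha_0+\alpha_1)<0,
\]
so $e^*\ne f'$. If $e^*\ne f$, then~\eqref{eq:pivot} gives $\eps_{e^*}\le g_f<\mu$. Thus $g_{e^*}>0$ whether or not $e^*=f$. Moreover, one end $a$ of $e^*$ has $\alpha_a\ge\mu/2$.

Among all pairs $(a,e)$ with $a\in e$ and $g_e\ge0$, choose one that maximizes $\zeta=\alpha_a+g_e$. We have just seen that such pairs exist and that $\zeta\ge\mu/2$. By~\eqref{eq:half}, after a new rotation and possibly a reflection, we may assume that $a=0$ and that $[0,k]$ is heavy.

\emph{A better pair.} Lemma~\ref{lem:fold} gives~\eqref{eq:fold} for some $L\ge1$. By~\eqref{eq:degree}, for $0\le j\le k-2$,
\[
h[0,j+2]-h[0,j]\le2+\rho_{\{j,j+1\}}\le2+\mu\le2(1+\zeta).
\]
So if~\eqref{eq:fold} holds for some $L\ge2$, it also holds for $L-2$. It fails for $L=0$, since $[0,k]$ is heavy. Hence it holds for $L=1$, that is,
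\[
h[0,k-1]<2k-1-\zeta.
\]
We extend this arc at each of its ends, using~\eqref{eq:degree}. At the right end we get
\[
2k\le h[0,k]<2k-\zeta+\alpha_{k-1},
\]
so $\alpha_{k-1}>\zeta$. At the left end we get
\[
h[-1,k-1]<2k-\zeta+\alpha_0=2k-g_e\le2k.
\]
Thus $[-1,k-1]$ is not heavy, and so $[k-1,2k-1]$ is heavy by~\eqref{eq:half}. Since $[0,k]$ is heavy too, the link $e'=\{k-1,k\}$ is a pivot, and therefore $g_{e'}>0$. The pair $(k-1,e')$ has $\alpha_{k-1}+g_{e'}>\zeta$, contradicting the maximality of $\zeta$.
\end{proof}

\section{Supersaturation of even cycles}
We turn to the two remaining results from the introduction. The first uses the supersaturation theorem of Erd\H{o}s and Simonovits, a proof of which is given in~\cite{JY}: for each $k\ge2$ there are $C_0,c_0>0$ such that every graph with $n$ nodes and $m\ge C_0n^{1+1/k}$ edges has at least $c_0(m/n)^{2k}$ cycles of length $2k$.

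\begin{proof}[Proof of Corollary~\ref{cor:dense}]
Given $s$, let $m'=\lceil C_0n^{1+1/k}+n(s/c_0)^{1/(2k)}\rceil$. If $m>m'$, keep only $m'$ of the edges. The remaining graph still has at least $s$ cycles of length $2k$. By the weighted AM--GM inequality,
\[
(m')^{2k/(k+1)}=O\bigl(n^2+(n^2)^{k/(k+1)}s^{1/(k+1)}\bigr)=O(n^2+s).
\]
So in either case the algorithm of Section~\ref{sec:alg} lists $\min\{s,t\}$ cycles in $\Ot(n^2+s)$ time. The last step in the proof of Theorem~\ref{thm:main} now applies with $M=n^2$.
\end{proof}

For the counterexample, we take the point--line configuration of Ruzsa and Szemer\'edi~\cite{RS}, built on a Behrend set~\cite{Beh}, and repeat every line.

\begin{proof}[Proof of Proposition~\ref{prop:false}]
Let $d\to\infty$, $D=2^d$ and $N=(rD)^d$. Some sphere around the origin contains at least $D^d/(dD^2)$ vectors of $\{0,\dots,D-1\}^d$. Reading these vectors as numbers in base $rD$ gives a set $S\subseteq\{0,\dots,N-1\}$ of size $N^{1-o(1)}$. Suppose that $as_1+bs_2=(a+b)s_3$, with $s_1,s_2,s_3\in S$ and positive integers $a,b$ satisfying $a+b\le r$. No carries occur, so the same equation holds for the vectors. A line meets a sphere at most twice, and hence $s_1=s_2=s_3$.

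Let $B=\{1,\dots,r\}\times\{1,\dots,(r+1)N\}$. For $1\le x\le N$ and $s\in S$, call $\{(i,x+is):1\le i\le r\}$ a \emph{line} of slope $s$. Let $A$ consist of $L=\lceil|B|^2/(N|S|)\rceil=N^{o(1)}$ copies of each line, and join every copy to its $r$ points. Then $m=r|A|$ and $|A|\ge|B|^2$. In particular $|B|$ and $(|A||B|)^{2/3}$ are at most $|A|$, and both stated inequalities follow.

A $6$-cycle contains three distinct points, any two of which lie on a line. They have distinct first coordinates $i<j<l$, and the slopes of the three lines satisfy $(j-i)s_1+(l-j)s_2=(l-i)s_3$. So the slopes are equal. Since the lines meet pairwise, they coincide. Every $6$-cycle thus uses three copies and three points of a single line, and there are at most $N|S|L^3r^3=|B|^{2+o(1)}$ of them.
\end{proof}

\section{Omitted proofs}\label{sec:omitted}
It remains to prove the three lemmas on uniform systems.

\begin{proof}[Proof of Lemma~\ref{lem:cover}]
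Let $C=|\I|$ and $B=C(2C)^C$. We first describe how to \emph{peel} a system $S$. This produces a remainder and, for each $I\in\I$, a subsystem $S^I$. If $S$ has an empty table, it covers nothing, and we let all these systems have only empty tables.

Otherwise, fix the numbers $d_{IJ}=|R_J|/|R_I|$ for $I\subsetneq J$ in $\I$, and start with empty sets $D_I$. On a working copy of $S$, apply the following operations, for any $I\subsetneq J$, as long as possible.
\begin{enumerate}
\item[(a)] If a tuple in table $I$ has more than $Bd_{IJ}$ extensions in table $J$, delete it and add it to $D_I$.
\item[(b)] If a tuple in table $I$ has fewer than $d_{IJ}/B$ extensions in table $J$, delete it and add these extensions to $D_J$.
\item[(c)] If the restriction of a tuple in table $J$ is absent from table $I$, delete the tuple.
\end{enumerate}
Each tuple is deleted at most once, so with counters and lists of extensions this takes $O(N\log N)$ time. The final working copy is the remainder. It either has an empty table, in which case we discard it, or it is $B^2$-uniform. Let $S^I$ be the original system $S$ with $R_I$ replaced by $D_I$.

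For a fixed pair $I\subsetneq J$, operation~(a) adds at most $|R_J|/(Bd_{IJ})=|R_I|/B$ tuples to $D_I$, and operation~(b) adds at most $|R_I|d_{IJ}/B=|R_J|/B$ tuples to $D_J$. Hence, for every $I$,
\begin{equation}\label{eq:shrink}
|D_I|\le C|R_I|/B=(2C)^{-C}|R_I|.
\end{equation}
Suppose that $x$ is covered by $S$ but not by the remainder. Consider the first time that a restriction of $x$ is deleted. All its other restrictions are still present, so the operation is (a) or (b), and it adds a restriction of $x$ to some $D_I$. Then $x$ is covered by $S^I$.

Peeling the systems $S^I$ recursively would create too many systems, so we merge those that arise by shrinking the same tables in different orders. Define a system $S_a$ for each vector $a\in\Z_{\ge0}^{\I}$, in increasing order of $|a|=\sum_Ia_I$. Let $S_0$ be the input. For $a\ne0$, let $S_a$ be the table-by-table union of the systems $(S_{a-\mathbf e_I})^I$ over all $I$ with $a_I>0$, where $\mathbf e_I$ is the unit vector of $I$. Every $S_a$ is a subsystem of the input. A tuple covered by $S_a$ is covered by its remainder or by some $S_{a+\mathbf e_I}$.

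Each union has at most $C$ terms. By~\eqref{eq:shrink} and induction, table $J$ of $S_a$ has size at most
\[
N\,C^{|a|}(2C)^{-Ca_J}.
\]
Some $J$ has $a_J\ge|a|/C$, and for this $J$ the bound is at most $N2^{-|a|}$. So $S_a$ covers nothing once $|a|>\log N$. We return the uniform remainders of the $O(\log^CN)$ systems $S_a$ with $|a|\le\log N$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:glue}]
If $J$ has a table, then $W_J=R_J$, because the tables of its subintervals are projections of $R_J$. Now let $i<j$ and let $i'$ be as in the statement, so $i'\le j-1$. Every subinterval of $[i,j]$ with a table lies in $[i,j-1]$ or in $[i',j]$. Hence $x\in W_{[i,j]}$ if and only if $x_{[i,j-1]}\in W_{[i,j-1]}$ and $x_{[i',j]}\in R_{[i',j]}$.

Each member of $W_{[i,j-1]}$ restricts to a member of $R_{[i',j-1]}$. Its number of extensions in $W_{[i,j]}$ is therefore positive and within a constant factor of $|R_{[i',j]}|/|R_{[i',j-1]}|$. This proves~\eqref{eq:step}, and the mirror image is symmetric. Any extension from an interval to a larger one is a sequence of at most $k$ such steps, so the joins form a uniform system and $h$ is monotone.

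Finally, a member of $W_{[i,l]}$ is determined by a member of $W_{[i,j]}$ and an extension of its last node to $W_{[j,l]}$. There are $O(|W_{[j,l]}|/|W_{[j,j]}|)$ such extensions, which gives~\eqref{eq:sub}.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:part}]
Suppose that $h[0,j]>h[0,j-1]$. Then every member of $W_{[0,j-1]}$ has more than $\log T$ extensions in $W_{[0,j]}$, and at most $j$ of them have $x_j\in\{x_0,\dots,x_{j-1}\}$. By Lemma~\ref{lem:glue}, only an $O(1/\log T)$ fraction of $W_{[0,p]}$ has this property. So the set $\mathcal Q$ of paths in $W_{[0,p]}$ contains at least half of its members.

Apply Lemma~\ref{lem:cover} to the system of all projections of $\mathcal Q$. Its tables have size at most $n^{k+1}\le T^{O(1)}$, so we get $(\log T)^{O(1)}$ uniform subsystems that together cover $\mathcal Q$. Take one whose table $\PP$ on $[0,p]$ is largest. Then $\ex\PP=h[0,p]$, and the other tables of this subsystem are the projections of $\PP$. Thus $\PP$ is a regular part.

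Now let $\PP$ be any regular part of $W_{[0,p]}$, and let $J$ be a subinterval. Each member of $W_J$ has $O(|W_{[0,p]}|/|W_J|)$ extensions in $W_{[0,p]}$. Hence $|\pi_J(\PP)|=\Omega(|\PP|\,|W_J|/|W_{[0,p]}|)$, and so $\ex{\pi_J(\PP)}=h(J)$. The other properties of a regular part are inherited from $\PP$.
\end{proof}

\end{document}
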